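# Universality of the Center Variety of Polynomial Differential Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the center variety of planar polynomial systems is as complicated as an arbitrary algebraic variety. For all large $n$, any given scheme of finite type over $\mathbb Q$ is, locally and up to a product with an affine space, an open subscheme of the scheme defined by the focus quantities of the general system of degree $n$. In particular, the center variety has components with no rational parameterization, and the Bautin ideal has embedded primes and components of any prescribed multiplicity. We also show that the center variety has at least $2^{cn^2}$ irreducible components.

## 1. Introduction

By a theorem of Poincaré and Lyapunov, a real planar system whose linear part is a rotation has a center exactly when it has a first integral $x^2+y^2+\cdots$. Dulac [D] took the existence of a first integral $xy+\cdots$ as the definition of a center of a complex system. To treat both cases together, fix a nondegenerate quadratic form $q\in\mathbb Q[x,y]$ and consider the systems

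$$\dot x=P(x,y)=q_y+\cdots,\qquad \dot y=Q(x,y)=-q_x+\cdots, \tag{1}$$

where the dots are arbitrary terms of degrees $2,\dots,n$. Poincaré's case is $q=-(x^2+y^2)/2$, and Dulac's is $q=xy$. We write

$$X=P\partial_x+Q\partial_y,\qquad \omega=P\,dy-Q\,dx=dq+\cdots.$$

There is a formal series $\Psi=q+\cdots$ such that

$$X(\Psi)=g_{11}q^2+g_{22}q^3+\cdots. \tag{2}$$

The *focus quantities* $g_{kk}$ are polynomials over $\mathbb Q$ in the coefficients of (1).

**Definition 1.** The ideal $\mathcal B_n=\langle g_{11},g_{22},\dots\rangle$ is the *Bautin ideal*. The affine $\mathbb Q$-scheme $\mathcal C_n$ that it defines is the *center scheme*, and $\mathcal V_n=\mathcal C_n(\mathbb C)$ is the *center variety*.

The center problem asks for a description of $\mathcal V_n$, and in particular of its irreducible components. Bautin [B] showed that the ideal $\mathcal B_n$ governs the number of limit cycles born at the origin.

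For $n=2$ there are four components and the ideal is radical. For $n=3$ many families are known [Zo, vB]. Few results hold in every degree. Ilyashenko [I] proved that the Hamiltonian systems form a component. Movasati [Mo] found logarithmic components indexed by the partitions of $n+1$ (see also [GM]), and Zare [Za] found components consisting of pull-backs.

Jarrah, Laubenbacher and Romanovski [JLR] determined the ideal and the dimension of the variety of symmetric systems. They observed that components of center varieties usually have rational parameterizations, and used these to prove that certain Bautin ideals are radical, and so to bound cyclicity. They also met a cubic subfamily whose ideal is not radical.

These results leave open which varieties can be components of $\mathcal V_n$, and how far $\mathcal B_n$ can be from radical. In this paper we answer both questions up to a product with an affine space: everything occurs.

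**Theorem 1.** *Let $Y$ be a scheme of finite type over $\mathbb Q$ and let $\xi\in Y(\mathbb C)$. For every sufficiently large $n$ there are an integer $N$ and an open subscheme of $Y\times\mathbb A^N$ which meets the fiber over $\xi$ and is isomorphic over $\mathbb Q$ to an open subscheme of $\mathcal C_n$.*

**Theorem 2.**

1. *Let $W$ be an irreducible variety over $\overline{\mathbb Q}$. For all large $n$, some component of $\mathcal V_n$ is birational to the product of $W$ and an affine space. In particular, for large $n$ some components have no rational parameterization.*
2. *Let $k\ge1$. For all large $n$, the ideal $\mathcal B_n$ has multiplicity exactly $k$ along some component, and it has embedded primes.*
3. *The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of components of all the $\mathcal V_n$.*
4. *Every germ of a real algebraic set defined over $\mathbb Q$ is, after multiplication by some $\mathbb R^N$, isomorphic to a germ of the set of real centers of some degree.*

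Every component of $\mathcal V_n$ is defined over $\overline{\mathbb Q}$, so part 1 determines exactly which stable birational types occur.

The logarithmic components number $\exp(O(\sqrt n))$. The total number of components is at least exponential in the number of coefficients of (1).

**Theorem 3.** *Let $n\ge500$ and $r=\lfloor n/250\rfloor$. Then $\mathcal V_n$ has at least $2^{r(r-1)/2}/r!$ irreducible components.*

All the systems we construct have rational first integrals. In Section 2 we attach to a configuration of lines a family of rational functions having these lines as double components of level curves. In Section 3 we prove that a deformation which preserves one center preserves the first integral, the lines and their incidences. Section 4 contains the applications. We obtain no new bounds on cyclicity.

Reducing such a statement to Mnëv's theorem [Mn] on configurations is the strategy of Vakil's "Murphy's law" [V]. Passing from one center to many by monodromy is Ilyashenko's idea [I]. The arguments of [I, Mo] use the homology of an entire level curve. We use only the vanishing cycles of one isolated singularity, and then apply Noether's $AF+BG$ theorem to obtain a form of Godbillon–Vey type.

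## 2. Centers Attached to Configurations of Lines

In this section we construct a scheme $T$, fibered over a space of configurations, and a morphism $T\to\mathcal C_n$.

We denote by $\mathrm{Pol}_j$ the polynomials of degree at most $j$. The degree of a rational function $f$ is that of its numerator minus that of its denominator, and $f^\infty$ is the quotient of their top homogeneous parts. A curve and its equation are denoted by the same letter.

Coefficients may lie in a Noetherian $\mathbb Q$-algebra $\Lambda$. Conditions such as "nonzero", "distinct" and "coprime" are then imposed over every residue field, so they are open conditions. Each of two nonzero coprime polynomials is a nonzerodivisor modulo the other. Hence a polynomial divisible by both is divisible by their product.

We need the following standard fact over rings with nilpotents.

**Lemma 1.** *A system (1) over $\Lambda$ lies in $\mathcal C_n(\Lambda)$ if and only if it has a formal first integral $\Psi=q+\cdots$. In that case every formal first integral is a series in $\Psi$, and $d\Psi=\nu\omega$ for a unit $\nu\in\Lambda[[x,y]]$.*

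*Proof.* The linear part $X_1$ of $X$ acts on forms of degree $j$. Its kernel is spanned by $q^{j/2}$ for even $j$ and is zero for odd $j$, and it is complementary to the image.

Suppose that $X(\Psi)=0$ and that $X(\Theta)$ has order at least $j$. By subtracting a polynomial in $\Psi$ we can make $\Theta$ of order at least $j$. So the part of degree $j$ of $X(\Theta)$ lies in the image of $X_1$. Applied to the series in (2), this shows successively that all $g_{kk}$ vanish. The same subtraction expresses any first integral as a series in $\Psi$.

The converse is clear from (2). The last assertion holds because $P,Q$ are formal coordinates. ∎

An *incidence scheme* parameterizes distinct labelled points and distinct labelled lines of $\mathbb P^2$, with all incidences and non-incidences prescribed. One requires that the first four points be the standard frame, that any two lines share a labelled point, and that each line contain at least three labelled points. We use Mnëv's theorem in the form proved by Lee and Vakil.

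**Theorem 4** ([LV, §2.1]). *Let $Y$ be an affine scheme of finite type over $\mathbb Z$ and let $\xi$ be a point of $Y$. Then some incidence scheme is isomorphic to an open subscheme of some $Y\times\mathbb A^m$ whose image in $Y$ contains $\xi$.*

The construction in [LV] is made for closed points $\xi$. This suffices, since the image is open.

**Definition 2.** A *type* $\tau$ consists of finite sets of *marked points* and *marked lines*, an incidence relation, an integer $e_p$ for each marked point $p$, and a set $\Sigma$ of pairs of marked lines. We allow two kinds.

* An *incidence type* has the points, lines and incidences of an incidence scheme, and $\Sigma=\emptyset$. The $e_p$ are pairwise distinct, and $e_p\ge2k+3$ if $p$ lies on $k$ marked lines.
* A *graph type* has no marked points, at least two marked lines, and arbitrary $\Sigma$.

A *realization* of $\tau$ consists of distinct points and distinct lines of $\mathbb P^2$ with exactly the given incidences, such that no three lines meet outside the marked points. The realizations form a $\mathbb Q$-scheme $I_\tau$.

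**Lemma 2.** *Let $z_1,\dots,z_k\in\mathbb P^1(\mathbb C)$ be distinct, let $c_1,\dots,c_k\in\mathbb C$ be distinct, and let $e\ge2k+3$. There is a rational function of degree $e$ with $2e-2$ distinct critical points and distinct finite critical values, for which $z_i$ is critical with value $c_i$. Its other critical points and values can be made to avoid given finite sets.*

*Proof.* Let $a$ be a binary form of degree $k$ with zeros $z_i$. Fix a squarefree form $g$ of degree $e$ prime to $a$, and a form $f_0$ of degree $e$ such that $f_0/g-c_i$ vanishes twice at each $z_i$. Consider $(f_0+a^2S)/g$, where $S$ is a general form of degree $e-2k\ge3$. This function has degree $e$, and the $z_i$ are simple critical points.

Away from the zeros of $ag$, the choice of $S$ prescribes freely the 2-jet at one point, or the 1-jets at two points. A degenerate critical point, or one with a given value, imposes two conditions and depends on one parameter. Two critical points with equal values impose three conditions and depend on two parameters. A critical point at a given place imposes one condition. A general $S$ avoids all of these. ∎

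**Definition 3.** An *arrangement* of type $\tau$ consists of a realization in the affine plane, a value $c_L$ for each marked line $L$, and a pair $(f_p,g_p)$ for each marked point $p$. Here $f_p,g_p$ are forms of degree $e_p$ in coordinates centered at $p$, given up to a common scalar, and $L^2$ divides $f_p-c_Lg_p$ for every marked line $L$ through $p$.

We require that $f_p/g_p$ have degree $e_p$ and $2e_p-2$ distinct critical directions, with finite critical values. The unmarked lines through $p$ in these directions are called *auxiliary*, and each carries the corresponding critical value. Let $A_1,\dots,A_r$ be all the marked and auxiliary lines, with values $c_1,\dots,c_r$. We also require that:

* the lines are distinct, pairwise nonparallel, and miss the origin;
* the values $c_i$ are distinct;
* an auxiliary line contains only one marked point;
* no three lines meet outside the marked points.

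The number $r\ge2$ depends only on $\tau$. The divisibility conditions on $(f_p,g_p)$ are linear and independent. So the scheme $\mathcal A_\tau$ of arrangements is open in a product of projective bundles over an open part of $I_\tau\times\mathbb A^l$, where $l$ is the number of marked lines. After a general projective transformation, every complex realization extends to an arrangement: apply Lemma 2 at the marked points one after another.

The auxiliary lines can be numbered on a finite étale cover of $\mathcal A_\tau$. Our constructions do not depend on the numbering, so they descend to $\mathcal A_\tau$.

Normalize $A_i(0)=1$ and put $A=A_1\cdots A_r$. A *vertex* is an intersection point of two of the lines. It is *special* if it comes from a pair in $\Sigma$. At an unmarked vertex $p=A_i\cap A_j$ put

$$e_p=2,\qquad (f_p,g_p)=(c_jA_i^2+c_iA_j^2,\ A_i^2+A_j^2).$$

At every vertex, the product $W_p$ of the lines through $p$ is a form of degree $2e_p-2$ centered at $p$. We consider pairs of polynomials $(F,D)$ satisfying

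$$F\equiv c_iD\pmod{A_i^2}. \tag{3}$$

**Lemma 3.** *At each vertex $p$ there are forms $f_p^*,g_p^*$ of degree $3e_p-4$ such that the solutions of (3), for the lines through $p$, are the polynomial combinations of $(f_p,g_p)$ and $(f_p^*,g_p^*)$. The ideal $J_p=\langle g_p,g_p^*\rangle$ contains all forms of degree $4e_p-5$ centered at $p$, and $\Lambda[x,y]/J_p$ is finite and flat over $\Lambda$.*

*Proof.* We have $f_pD-g_pF\equiv-g_p(F-c_iD)$ modulo $A_i^2$, and $g_p$ is prime to $W_p$. So the congruences say that $f_pD-g_pF=wW_p^2$ for some polynomial $w$.

The forms $f_p,g_p$ are coprime and $4e_p-4\ge2e_p-1$, so we can solve $f_pg_p^*-g_pf_p^*=W_p^2$. Then $(F,D)-w(f_p^*,g_p^*)$ is a multiple of $(f_p,g_p)$.

A common factor of $g_p$ and $g_p^*$ would divide $W_p^2$, so there is none. Thus $J_p$ is a complete intersection of degrees $e_p$ and $3e_p-4$, which gives the remaining claims. ∎

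From now on let $n\ge250r$ and $s=n-4r-1$.

**Definition 4.** The scheme $T=T_{\tau,n}$ parameterizes arrangements together with polynomials $F,G,\Gamma$ of degrees $s+2r$, $2r+1$, $r+1$. With $D=G\Gamma^3$, they must satisfy:

* **(T1)** $G(0)=\Gamma(0)=1$ and $F=q+\cdots$.
* **(T2)** The congruences (3) hold for all $i$, and $\Gamma$ vanishes at the special vertices.
* **(T3)** At a special vertex, $G\neq0$ and $\Gamma$ is smooth and transversal to both lines. At any other vertex $p$, $\Gamma\ne0$ and the parts of degree $e_p$ of $F$ and $D$ at $p$ are coprime.
* **(T4)** The form $(FG\Gamma/A)^\infty$, of degree $n+1$, is squarefree.

Conditions (T3) and (T4) are open. The factor $\Gamma$ is included for the sake of Theorem 3.

**Proposition 1.** *Every point of $T$ has a neighborhood which is isomorphic over $I_\tau$ to an open subscheme of the product of $I_\tau$ and an affine space.*

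*Proof.* It suffices to show that $T$ is open in a tower of affine bundles over $\mathcal A_\tau$.

The polynomial $U_p=A/W_p$ is nonzero at $p$ and vanishes at the other vertices. So the linear conditions on $\Gamma$ are independent.

At a special vertex, $\Gamma^3\in J_p$. At any other vertex, $D\in J_p$ is equivalent to $G\in J_p$. For $p'\ne p$ we have $U_p^2\in J_{p'}$. Indeed, $U_p$ is divisible by every line through $p'$ except at most one, say $A_i$, and then $(c_iU_p^2,U_p^2)$ solves (3) at $p'$. The polynomials in $U_p^2\,\mathrm{Pol}_{4e_p-6}$ have degree at most $2r-2$, and they show that

$$\mathrm{Pol}_{2r+1}\longrightarrow\bigoplus_p\Lambda[x,y]/J_p$$

is onto. Hence $G$ also ranges over a vector bundle. Since $A$ and $A^2$ satisfy the linear conditions on $\Gamma$ and $G$, the normalizations at the origin define affine subbundles.

Given $G$ and $\Gamma$, the congruences (3) have local solutions in $\mathcal O_{\mathbb P^2}(5r+4)$. Near a vertex this is Lemma 3, and elsewhere at most one line is involved. Two solutions differ by a multiple of $A^2$. Since $H^1(\mathbb P^2_\Lambda,\mathcal O(j))=0$ for all $j$, there is a global solution $F_0\in\mathrm{Pol}_{5r+4}$. The solutions of degree at most $s+2r$ are

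$$F=F_0+A^2S,\qquad S\in\mathrm{Pol}_s, \tag{4}$$

and (T1) prescribes the 2-jet of $S$ at the origin. ∎

To a point of $T$ we associate

$$H=\frac FD,\qquad V=AG\Gamma,\qquad \mu=\frac A{G^2\Gamma^4},\qquad B_i=\frac{F-c_iD}{A_i^2},$$

and the form $\omega$ defined by $dH=\mu\omega$. Explicitly,

$$A\omega=G\Gamma\,dF-F\Gamma\,dG-3FG\,d\Gamma. \tag{5}$$

The right side does not change when $F$ is replaced by $A_i^2B_i$, so it is divisible by $A$. Thus $\omega=dq+\cdots$ is a polynomial form of degree at most $n$. By Lemma 1 we obtain a morphism

$$\varphi:T\longrightarrow\mathcal C_n.$$

The same substitution gives

$$(A/A_i)\,\omega\equiv2G\Gamma B_i\,dA_i\pmod{A_i}. \tag{6}$$

Below, $C$ ranges over the curves $A_1,\dots,A_r,G,\Gamma$. Wedging (6) with $dA_i$, and (5) with $dG$ and $d\Gamma$, shows that they are invariant:

$$X(C)=k_CC\quad\text{for a polynomial }k_C. \tag{7}$$

**Proposition 2.** *For $t\in T(\mathbb C)$, the forms $P^\infty,Q^\infty$ of the system $\varphi(t)$ are coprime and of degree $n$. Two complex points, possibly of different types, which give the same system have the same $A,F,G,\Gamma$. For an incidence type, $\varphi$ is injective on $T(\mathbb C)$.*

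*Proof.* By (4), the top part of $\omega$ is

$$\omega^\infty=(VS)^\infty\,d\log H^\infty,\qquad H^\infty=\left(\frac{A^2S}{G\Gamma^3}\right)^\infty.$$

Its contraction with $x\partial_x+y\partial_y$ is $(\deg H)(VS)^\infty$, and $\deg H=n-7r-5>0$. So a common linear factor of the coefficients of $\omega^\infty$ would divide $(VS)^\infty$. By (T4), each of the $n+1$ linear factors of $(VS)^\infty$ is simple and occurs in $H^\infty$ with nonzero exponent. Hence none of them divides $\omega^\infty$. This proves the first claim.

The top part $X^\infty$ of $X$ is not radial, so its homogeneous first integrals of degree zero are constant. Let $\rho$ be a nonconstant rational first integral of $X$. Then $\rho^\infty$ is a first integral of $X^\infty$, and after subtracting a constant from $\rho$ we may assume $\deg\rho\neq0$. The function $(\rho^\infty)^{\deg H}/(H^\infty)^{\deg\rho}$ is constant. So the numerator and denominator of $\rho$ have total degree at least $n+1$.

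If two points give the same system, the ratio of their integrating factors $\mu$ is a first integral whose numerator and denominator have total degree at most $18n/250+12<n+1$. It is therefore constant, and equal to $1$ by the normalizations. Since $V$ is squarefree, $\mu$ determines $A,G,\Gamma$. Then $dH=\mu\omega$ and $H(0)=0$ determine $F$.

For an incidence type, the marked point $p$ is the only vertex on exactly $2e_p-2$ lines. The marked points determine the marked lines, and $H$ determines their values. By Lemma 3 and (T3), the pair $(f_p,g_p)$ is proportional to the pair of initial forms of $(F,D)$ at $p$. ∎

## 3. Vanishing Cycles and Deformations of the Centers

In this section we show that $\varphi$ is smooth at suitable points, and deduce Theorem 1.

Call a function $\Phi$ *exact at $z$* if $\Phi=X(\psi)$ for a formal series $\psi$ at $z$.

**Definition 5.** A point of $T(\mathbb C)$ is *good* if the following hold.

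* **(G1)** $G$ and $\Gamma$ are irreducible. Outside the vertices, any two of the curves $C$ meet transversally and no three meet.
* **(G2)** $F\ne0$ on $G\cap\Gamma$, and $B_i\neq0$ at the points of $A_i\cap G$ and $A_i\cap\Gamma$ which are not vertices.
* **(G3)** $H$ is nonconstant on every irreducible curve of degree less than $s$ which is not contained in $V$.
* **(G4)** There is a set $Z$ of $(s-1)^2$ nondegenerate critical points of $H$ off $V$ with the following property. A rational function with poles only on $V$ which is exact at the origin is exact at every point of $Z$.

**Proposition 3.** *Every complex realization of $\tau$ is projectively equivalent to the realization underlying some good point.*

*Proof.* Move the realization and extend it to an arrangement. We ignore (T1) until the end. Choose $\Gamma$ and then $G$ general in the linear systems of Proposition 1.

The system for $\Gamma$ contains $A\,\mathrm{Pol}_1$, all $(A/A_i)\mathrm{Pol}_2$, and $U_p$ for nonspecial $p$. The system for $G$ contains $A^2\mathrm{Pol}_1$, all $(A/A_i)^2\mathrm{Pol}_3$, $U_p^2$ for special $p$, and $g_pU_p^2$ for marked $p$. So their base points in $\mathbb P^2$ are vertices, and both define maps with two-dimensional image. Bertini's theorem gives (G1) and shows that $V^\infty$ is squarefree.

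The members just listed also give (T3). At a special vertex $A_i\cap A_j$, the linear parts of $A/A_i$ and $A/A_j$ are independent. At a marked point, $G$ has order exactly $e_p$, and Lemma 3 applies. At any other vertex, the quadratic parts of $D$ and $F$ are $aA_i^2+bA_j^2$ and $c_jaA_i^2+c_ibA_j^2$ with $ab\ne0$, and these are coprime.

A general $S$ in (4) satisfies (T4) and (G2). By the count in Lemma 2, the critical points of $H$ off $V$ are nondegenerate and have distinct values.

For (G3), fix a constant $c$ and an irreducible curve of degree $j<s$ not contained in $V$. The $S$ for which $H=c$ on this curve form an empty set or an affine subspace of codimension $j(2s-j+3)/2$. The curve and the constant depend on $j(j+3)/2+1$ parameters. The difference is $j(s-j)-1>0$, so a general $S$ satisfies (G3).

Now fix a point $o\notin V$. Since $A^2/D$ is a unit at $o$, there is $S_0\in\mathrm{Pol}_s$ for which

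$$H=x^s+y^s+\text{higher terms}$$

in coordinates centered at $o$. This singularity has Milnor number $(s-1)^2$. Take $S$ general and close to $S_0$. Then $H$ is a Morsification of the singularity in a ball disjoint from $V$. Let $Z$ be the set of its critical points in the ball.

Near $z\in Z$ choose coordinates with $H=H(z)+uv$. Then $X=w(u\partial_u-v\partial_v)$ for a unit $w$. A function $\Phi$ is exact at $z$ if and only if all coefficients $\phi_k$ of $(uv)^k$ in $\Phi/w$ vanish. Let $dt$ be the time form of $X$ on the level curves. Over the cycle $\delta_z$ vanishing at $z$, on the level $uv=h$, we have

$$\oint_{\delta_z}\Phi\,dt=2\pi i\sum_k\phi_kh^k.$$

So $\Phi$ is exact at $z$ if and only if this period vanishes identically.

Choose a distinguished basis $(\delta_z)_{z\in Z}$ of the homology of the Milnor fiber. The classes whose periods vanish identically form a subspace invariant under monodromy. If it contains $\delta_z$ and $\langle\delta_z,\delta_{z'}\rangle\ne0$, it contains $\delta_{z'}$, by the Picard–Lefschetz formula. The Dynkin diagram of an isolated singularity is connected (Gabrielov, Lazzeri; see [AGV, Ch. 3]). Hence exactness at one point of $Z$ implies exactness at all of them.

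Finally, move a point $z\in Z$ to the origin. Subtract $H(z)$ from $H$, from the $c_i$ and from the $f_p/g_p$. Rescale the equations of the curves, and make a linear change of coordinates taking the quadratic part of $H$ to $q$. This gives (T1). ∎

For the rest of the section we fix a good point.

**Lemma 4.**

1. *At a vertex, the linear part of $X$ is a nonzero scalar matrix.*
2. *Wherever $A_i$ meets another curve $C$, the field $X$ vanishes and has nonzero eigenvalues with positive ratio.*
3. *At the points of $G\cap\Gamma$, the field $X$ vanishes and $k_G+k_\Gamma\ne0$.*
4. *Each $A_i$ contains an unmarked vertex, a point of $G$ and a point of $\Gamma$ which are not vertices, and a zero of $B_i$ lying on no other curve $C$.*

*Proof.* Let $f,g$ be the initial forms of $F,D$ at a vertex $p$. We have $A\Gamma^2\omega=D\,dF-F\,dD$. In coordinates centered at $p$, the form $g\,df-f\,dg$ is a nonzero constant times $\mathrm{Jac}(f,g)(x\,dy-y\,dx)$.

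At a nonspecial vertex, the Jacobian is nonzero, has degree $2e_p-2$, and is divisible by each line through $p$. So it is proportional to $W_p$. At a special vertex, take multiples $u,v$ of $A_i,A_j$ with $g=(u+v)^3$. Then (3) gives $f=c_ig+(c_j-c_i)(u^3+3u^2v)$, and the Jacobian is a nonzero multiple of $uv(u+v)^2$. In both cases it is proportional to the initial form of $A\Gamma^2$. This proves 1.

At a point of $A_i\cap G$ or $A_i\cap\Gamma$ which is not a vertex, (G1) and (G2) give coordinates with $H-c_i=v^2/u^m$, where $m=1$ or $3$. There $X$ is a unit times $2u\partial_u+mv\partial_v$. On $G\cap\Gamma$ we can write $H=1/(uv^3)$, and $X$ is a unit times $3u\partial_u-v\partial_v$. This proves 2 and 3.

For a graph type all vertices are unmarked. For an incidence type, $A_i$ misses some marked point, and it meets an auxiliary line through that point in an unmarked vertex.

Since $\sum_{p\in A_i}(2e_p-3)=r-1$, we have $\sum_{p\in A_i}e_p\le2r-2$. By (T3) and (3), $G$ meets $A_i$ with multiplicity exactly $e_p$ at a nonspecial vertex. So the vertices account for at most $2r-2$ of the $2r+1$ intersections of $A_i$ with $G$, and at most $r-1$ of the $r+1$ with $\Gamma$. By (T4), none of these intersections is at infinity.

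By Proposition 2, $X$ has $n$ zeros on $A_i$, counted with multiplicity. Those on the other curves are simple and number at most $4r+1$. So there is a further zero, and $B_i$ vanishes there by (6). ∎

We use two classical facts. The first is Noether's theorem: if $f^\infty$ and $g^\infty$ are coprime, every element of $\langle f,g\rangle$ of degree at most $j$ equals $af+bg$ with $\deg af,\deg bg\le j$. The second is that a closed rational 1-form on $\mathbb C^2$ with poles on irreducible curves $f_j$ equals $\sum\lambda_j\,d\log f_j+d\rho$, where $\lambda_j\in\mathbb C$ and $\rho$ is rational with poles only on these curves [CM].

The next proposition is the main step. It turns a formal condition at one point into a global identity.

**Proposition 4.** *Let $\Phi=\sum_CE_C/C$, where the $E_C$ are polynomials. Suppose that $\deg\Phi\le n-1$ and that $\Phi$ is exact at the origin. Then*

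$$\Phi=\sum_C\lambda_Ck_C+X\Big(\sum_C\frac{a_C}{C}\Big)$$

*for constants $\lambda_C$ and polynomials $a_C$ with $\deg a_C\le\deg C$ and $a_C(0)=0$.*

*Proof.* **Step 1: division by $X$.** Put $v=\deg V=4r+2$. Then $s-1=n-v$ and $v\le0.02n$.

The algebra $\mathbb C[x,y]/\langle P,Q\rangle$ has dimension $n^2$, and the points of $Z$ are simple zeros of $X$. The local algebras at the other zeros therefore have total dimension

$$n^2-(n-v)^2\le0.04n^2.$$

Counting coefficients gives a nonzero polynomial $K$, of degree $\kappa\le\sqrt{0.08}\,n<0.29n$, which is zero in all these local algebras.

By (G4), $\Phi$ is exact at the points of $Z$, so it vanishes there. Hence $KV\Phi\in\langle P,Q\rangle$. By Noether's theorem, $KV\Phi=\alpha P+\beta Q$ with $\deg\alpha,\deg\beta\le\kappa+v-1$. Thus

$$\Phi=\theta(X),\qquad\theta=\frac{\alpha\,dx+\beta\,dy}{KV}.$$

**Step 2: $\theta$ is closed.** Let $z\in Z$ with $K(z)\neq0$, and write $\Phi=X(\psi)$ at $z$. The form $\theta-d\psi$ annihilates $X$, so it equals $\chi\omega$ for a formal series $\chi$. Both $\omega$ and $d\omega=-d\log\mu\wedge\omega$ vanish at $z$. Therefore so does $d\theta=d\chi\wedge\omega+\chi\,d\omega$.

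Write $d\theta=\Delta\,(KV)^{-2}dx\wedge dy$. The polynomial $K\Delta$ vanishes on $Z$ and has degree at most $3\kappa+2v<0.91n$. If it were nonzero, Bézout's theorem applied to it and a general combination of $P$ and $Q$ would give $|Z|<0.91n^2$. But $|Z|\ge0.96n^2$. So $d\theta=0$.

**Step 3: the poles of $\theta$.** Since $\theta$ is closed and $\theta(X)$ has poles only on $V$, any other polar curve of $\theta$ is invariant. Then $H$ is constant on it. Its degree is at most $\kappa<s$, which contradicts (G3). Hence

$$\theta=\sum_C\lambda_C\,d\log C+d\rho,\qquad X(\rho)=\Phi-\sum_C\lambda_Ck_C, \tag{8}$$

where $\rho$ has poles only on $V$. Contracting $\theta$ with $x\partial_x+y\partial_y$ shows that $\deg\rho\le0$.

Suppose that $\rho$ has a pole of order $k\ge2$ along some $C$. Since $X(\rho)$ has only simple poles, $X(\rho)/\rho$ vanishes on $C$. Put

$$w=\rho^2(H-c_i)^k,\qquad w=H^k/\rho,\qquad\text{or}\qquad w=H^k/\rho^3,$$

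according as $C$ is $A_i$, $G$ or $\Gamma$. Then $w$ has order zero along $C$, and $X(w)=0$ on $C$. So $w$ restricts to a nonzero constant on $C$.

For $C=A_i$, the function $w=(\rho A_i^k)^2(B_i/D)^k$ vanishes at the zero of $B_i$ given by Lemma 4, a contradiction. For $C=G$ or $\Gamma$, write $w=(HC^m)^k/(\rho C^k)^m$ with $m=1$ or $3$, and let $z$ tend to infinity along $C$. By (T4), $|HC^m|$ is comparable to $|z|^{\deg H+m\deg C}$, while $\rho C^k=O(|z|^{k\deg C})$. Since $\deg H>0$, the function $w$ is unbounded on $C$, again a contradiction. So $V\rho$ is a polynomial of degree at most $v$.

**Step 4: partial fractions.** Let $a$ be the restriction of $A_i\rho$ to the line $A_i$. By (8),

$$X(a)-k_{A_i}a=E_{A_i}\quad\text{on }A_i.$$

A pole of $a$ can occur only where $A_i$ meets another curve $C$. At such a point let $\alpha_1$ be the eigenvalue of $X$ along the line. The other eigenvalue $\alpha_2$ is the value of $k_{A_i}$. By Lemma 4, $j\alpha_1+\alpha_2\ne0$ for $j\ge1$, so a pole of $a$ of order $j$ would give a pole on the left side. Hence $a$ is a polynomial, and by (T4) its degree is at most one. Extend it to $a_{A_i}\in\mathrm{Pol}_1$.

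Now $\rho-\sum_ia_{A_i}/A_i=M/(G\Gamma)$ for a polynomial $M$ with $\deg M\le\deg G\Gamma$. By (8) and the form of $\Phi$, the function

$$G\Gamma\,X\Big(\frac M{G\Gamma}\Big)=X(M)-(k_G+k_\Gamma)M$$

vanishes on $G\cap\Gamma$. By Lemma 4, so does $M$. The intersection is transversal, so Noether's theorem gives $M=a_G\Gamma+a_\Gamma G$ with the required degrees. Replacing each $a_C$ by $a_C-a_C(0)C$ changes $\rho$ only by a constant. ∎

**Theorem 5.** *The morphism $\varphi:T\to\mathcal C_n$ is smooth at every good point $t$.*

*Proof.* We use the infinitesimal criterion [EGA, 17.14.2]. Let $R$ be a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$. Let $\varepsilon\ne0$ be annihilated by its maximal ideal, and put $R'=R/\varepsilon R$. We are given $t'\in T(R')$ lifting $t$, and a system $\tilde X\in\mathcal C_n(R)$ lifting $\varphi(t')$. We must lift $t'$ to a point of $T(R)$ which maps to $\tilde X$.

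Tildes denote objects over $R$, and plain letters denote the objects at $t$.

**Step 1: the error terms.** Lift the polynomials $A_i,G,\Gamma,F$ of $t'$ to $R$, keeping only their degrees and their normalizations at the origin. In particular, we impose no incidences on the lifted lines. Define $\tilde H$ and $\tilde\mu=\prod\tilde C^{m_C}$ by the same formulas as before, so that $m_C$ is $1$, $-2$ or $-4$.

The identity $dH=\mu\omega$ holds over $R'$. Therefore

$$\tilde\mu\tilde\omega-d\tilde H=\varepsilon\eta,\qquad \operatorname{div}\tilde X+\sum_Cm_C\frac{\tilde X(\tilde C)}{\tilde C}=\varepsilon\Phi, \tag{9}$$

where $\eta$ and $\Phi$ have complex coefficients. Here $G^2\Gamma^4\eta$ is a polynomial form of degree at most $n+r$, and $\deg\Phi\le n-1$. Differentiating the first equation gives

$$d\eta=\mu\Phi\,dx\wedge dy. \tag{10}$$

Since (7) holds over $R'$, each $\tilde X(\tilde C)$ is a multiple of $\tilde C$ plus $\varepsilon$ times a polynomial. Hence $\Phi$ has the form $\sum E_C/C$.

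By Lemma 1, $\tilde X$ has a formal first integral $\tilde\Psi=q+\cdots$. After composing it with a series in one variable, we may assume that over $R'$ it reduces to the function $H$ of $t'$. Then $d\tilde\Psi=(1-\varepsilon\psi)\tilde\mu\tilde\omega$ for some $\psi\in\mathbb C[[x,y]]$. This form is closed, which means that $\Phi=X(\psi)$.

So Proposition 4 applies. Replace $\tilde C$ by $\tilde C-\varepsilon a_C/m_C$. This subtracts $X(\sum a_C/C)$ from $\Phi$, and we may now assume that $\Phi=\sum\lambda_Ck_C$.

**Step 2: the first integral lifts.** Put $\theta=\sum\lambda_C\,d\log C$. Then (10) reads $d\eta=\theta\wedge dH$, so $\eta+H\theta$ is closed. Its polar part along $A_i$ is $\lambda_{A_i}c_i\,d\log A_i$. Hence there are constants $\gamma_G,\gamma_\Gamma$ and a rational function $\sigma$, with poles only on $G\Gamma$, such that

$$\eta+\sum_i\lambda_{A_i}(H-c_i)\,d\log A_i+\sum_{C=G,\Gamma}(\lambda_CH-\gamma_C)\,d\log C=d\sigma. \tag{11}$$

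The restriction of $\eta$ to each line $A_j$ is the differential of a rational function. To see this, restrict the first equation of (9) to the line $\tilde A_j=0$. There $\tilde\mu$ vanishes, and $\tilde H$ is a constant plus $\varepsilon$ times a rational function.

Restricting (11) to $A_j$, we conclude that the form

$$\sum_{i\ne j}\lambda_{A_i}(c_j-c_i)\,d\log A_i+\sum_{C=G,\Gamma}(\lambda_Cc_j-\gamma_C)\,d\log C$$

has no residues on $A_j$. We apply this at the points given by Lemma 4. The points of $G$ and $\Gamma$ which are not vertices give $\lambda_Cc_j=\gamma_C$ for all $j$. The $c_j$ are distinct, so $\lambda_C=\gamma_C=0$ for $C=G,\Gamma$. An unmarked vertex $A_i\cap A_j$ then gives $\lambda_{A_i}=0$, and every $A_i$ contains such a vertex.

Thus $\eta=d\sigma$, and we may take $\sigma(0)=0$. The pole orders of $\eta$ show that $\sigma=F_1/D$ for a polynomial $F_1$. Contracting $\eta$ with $x\partial_x+y\partial_y$ gives $\deg\sigma\le n-7r-5$, so $\deg F_1\le s+2r$. Replacing $\tilde F$ by $\tilde F+\varepsilon F_1$, we obtain

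$$d\tilde H=\tilde\mu\tilde\omega,\qquad\tilde H(0)=0. \tag{12}$$

In particular (T1) holds.

**Step 3: the arrangement lifts.** Choose affine coordinates $u,v$ over $R$ with $v=\tilde A_i$. By (12), both partial derivatives of $\tilde H$ vanish on $v=0$. So $\tilde H$ is congruent modulo $v^2$ to a constant $\tilde c_i\in R$. This is (3) over $R$, and (7) follows as before.

Let $p$ be a vertex, and let $\alpha\cdot\mathrm{Id}$ be the linear part of $X$ there. Since $\alpha\neq0$, the point $p$ lifts to a unique zero $\tilde p\in R^2$ of $\tilde X$. If $C$ passes through $p$ and is smooth there, then $k_C(p)=\alpha$. Evaluating (7) at $\tilde p$ then gives $\tilde C(\tilde p)=0$. So all lines through $p$ lift to lines through $\tilde p$, and $\tilde\Gamma$ passes through $\tilde p$ if $p$ is special. Two of the lines determine $\tilde p$, so it reduces to the corresponding vertex of $t'$.

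Let $p$ be marked. Both $\tilde F$ and $\tilde D$ satisfy $\tilde X(f)=\tilde kf$, where $\tilde k=\tilde k_G+3\tilde k_\Gamma$, and $k(p)=e_p\alpha$. On forms of degree $j$ centered at $\tilde p$, the lowest order part of the operator $\tilde X-\tilde k$ reduces to the scalar $(j-e_p)\alpha$ modulo the maximal ideal. It is therefore invertible for $j<e_p$. By induction on $j$, the polynomials $\tilde F$ and $\tilde D$ have no terms of degree less than $e_p$ at $\tilde p$.

Let $(\tilde f_p,\tilde g_p)$ be their parts of degree $e_p$. This pair satisfies (3) for all $2e_p-2$ lines through $\tilde p$. So these lines are its critical directions, with critical values $\tilde c_i$. By Lemma 3 and (T3), it reduces to a unit multiple of the pair of $t'$.

We have obtained an arrangement and polynomials over $R$ satisfying (T1) and (T2). The open conditions hold because they hold at $t$. This point of $T(R)$ lifts $t'$, and by (12) it maps to $\tilde X$. ∎

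*Proof of Theorem 1.* We may assume that $Y$ is affine. Apply Theorem 4 to a model of $Y$ over $\mathbb Z$, and pass back to $\mathbb Q$. This gives an incidence scheme $I$ which is open in $Y\times\mathbb A^m$ and has a complex point over $\xi$. Let $\tau$ be a corresponding incidence type, and let $n\ge250r$.

The realizations whose first four points form a frame are an open subscheme of $I_\tau$ isomorphic to $\mathrm{PGL}_3\times I$. By Proposition 3 there is a good point $t$ lying over this subscheme and over $\xi$. Since $\mathrm{PGL}_3$ is open in $\mathbb P^8$, Proposition 1 gives a neighborhood $U$ of $t$ which is isomorphic over $Y$ to an open subscheme of $Y\times\mathbb A^N$.

By Theorem 5 we may shrink $U$ so that $\varphi$ is smooth on it. By Proposition 2, $\varphi$ is injective on complex points. Hence $\varphi|_U$ is étale and universally injective, so it is an open immersion [EGA, 17.9.1]. ∎

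## 4. Applications to the Components of the Center Variety

In this section we prove Theorems 2 and 3. We use two elementary facts. The closure of a nonempty irreducible open subset of $\mathcal V_n$ is a component, and two disjoint open subsets cannot meet the same component.

*Proof of Theorem 2.*

1. Choose an affine open subset $W_0\subset W$ and a model of it over a number field. Regard this model as a scheme $Y$ over $\mathbb Q$. Over $\mathbb C$, the scheme $Y$ is a disjoint union of conjugates of $W_0$. Take $\xi$ in $W_0$. Theorem 1 identifies a nonempty open subset of $W_0\times\mathbb A^N$ with an open subset of $\mathcal V_n$, and its closure is the required component. If $W$ is a curve of positive genus, no affine space maps dominantly to this component.

2. Apply Theorem 1 to $\operatorname{Spec}\mathbb Q[u]/\langle u^k\rangle$, and to $\operatorname{Spec}\mathbb Q[u,v]/\langle u^2,uv\rangle$ with $\xi$ the origin.

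3. Let $\mathbb K$ be a finite Galois extension of $\mathbb Q$, and take $Y=\operatorname{Spec}\mathbb K$. We obtain $[\mathbb K:\mathbb Q]$ components which are permuted simply transitively by $\mathrm{Gal}(\mathbb K/\mathbb Q)$. Every nontrivial element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts nontrivially on some such $\mathbb K$.

4. Take $q=-(x^2+y^2)/2$ and a real point $\xi$. The open subscheme in Theorem 1 meets the fiber over $\xi$ in a nonempty Zariski open set, which contains a real point. The isomorphism is defined over $\mathbb Q$, so it identifies the germs of the real loci at that point. ∎

*Proof of Theorem 3.* A graph on $r$ vertices defines a graph type, realized by $r$ general lines. By Proposition 3 and Theorem 5, $\varphi$ is smooth on a nonempty open subset of the corresponding scheme $T$. Smooth morphisms are open, so its image is a nonempty open subset of $\mathcal V_n$.

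By Proposition 2, a system in this image determines $A$ and $\Gamma$. They determine the graph up to isomorphism: two lines of $A$ are adjacent when their intersection lies on $\Gamma$. So nonisomorphic graphs give disjoint open sets. There are at least $2^{r(r-1)/2}/r!$ isomorphism classes of graphs. ∎

The components in Theorem 2 are large. For fixed $Y$, formula (4) gives

$$N\ge\binom{s+2}{2}-6=\frac{n^2}{2}-O(n),$$

while the variety of symmetric systems has dimension $(n^2+3n-2)/2$ by [JLR]. Thus every stable birational type already occurs among components that are asymptotically at least as large as the symmetry variety.
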